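\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Non-dispersing small solutions below the cubic power]{Non-dispersing solutions with small Schwartz data for the 1D focusing Schr\"odinger equation below the cubic power}
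\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $1<p<3$ the focusing Schr\"odinger equation on the line with nonlinearity $|u|^{p-1}u$ has solutions that do not decay, although their initial data are smooth, compactly supported, and arbitrarily small in any prescribed weighted Sobolev norm. Such data fill an open set. The cubic power is therefore the exact threshold for the dispersion of small localized solutions. Our solutions first spread like free waves and then break up into many self-trapped droplets. The proof combines a hodograph construction, a solvability estimate for a linearized equation whose Cauchy problem is exponentially unstable, and a convexity argument that keeps the droplets from dispersing at any later time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper concerns the focusing Schr\"odinger equation
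\begin{equation}\label{equ:NLS}
i\partial_t u+\partial_x^2u+|u|^{p-1}u=0,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R .
\end{equation}
For $1<p<5$ it is globally well-posed in $H^1(\R)$, and its solutions conserve mass, momentum, and energy. It has solitary waves $e^{i\omega t}Q_\omega(x)$ with $Q_\omega(x)=\omega^{1/(p-1)}Q_1(\sqrt\omega x)$. We measure initial data in the spaces
\[
\Sigma^k:=\{f: f\in H^k(\R),\ \langle x\rangle^kf\in L^2(\R)\},\qquad k\geq1,
\]
whose norms together define the topology of the Schwartz class.

For $p=3$, Y.~Li \cite{Li25}, building on Li--L\"uhrmann \cite{LL24}, proved by perturbative methods that the solitary waves are fully asymptotically stable in $\Sigma^1$, with a radiation term that decays like $t^{-1/2}$ in $L^\infty$. The stated purpose of that work is to develop methods for other Schr\"odinger models with low-power nonlinearities. Any such theory rests on a more basic fact: small localized radiation, left to itself, disperses. This is true for $p=3$ by Hayashi--Naumkin \cite{HN98}, and for $p>3$ by a direct energy estimate for $(x+2it\partial_x)u$.

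For $p<3$, the evident obstruction comes from small solitary waves. Since $\|x^kQ_\omega\|_{L^2}\sim\omega^{\frac1{p-1}-\frac14-\frac k2}$, they are small in $\Sigma^k$ only if $k<\frac2{p-1}-\frac12$. They are thus absent from a small ball of $\Sigma^1$ when $p\geq\frac73$, and from a small ball of $\Sigma^k$ for any $p>1$ once $k$ is large. One could hope that enough smoothness and localization restore dispersion. Our main result shows that they do not.

\begin{theorem}\label{thm:main}
Let $1<p<3$, let $k\geq1$ be an integer, and let $\eps_0>0$. There is a non-empty open set $\mathcal O\subset\Sigma^k$ with the following properties:
\begin{enumerate}[leftmargin=1.8em]
\item Smallness of the data: $\|u_0\|_{\Sigma^k}<\eps_0$ for all $u_0\in\mathcal O$.
\item Absence of decay: for every $u_0\in\mathcal O$ the solution to \eqref{equ:NLS} satisfies
\[
\inf_{t\geq0}\|u(t)\|_{L^q(\R)}>0\qquad\text{for all }2<q\leq\infty .
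\]
\end{enumerate}
In particular, there are data $u_{0,j}\in C_c^\infty(\R)$ that tend to zero in the Schwartz class and whose solutions do not decay.
\end{theorem}

Some comments are in order.

\begin{remark}
Together with the results quoted above, Theorem~\ref{thm:main} gives a sharp dichotomy. There is a neighborhood of zero in the Schwartz class on which all solutions to \eqref{equ:NLS} tend to zero in $L^\infty$ if and only if $p\geq3$. Below the cubic power there is no small data modified scattering theory in weighted Sobolev spaces, whatever phase correction is allowed.
\end{remark}

\begin{remark}
The part of the proof that reaches infinite time is a criterion for the absence of decay, Proposition~\ref{prop:criterion}. It applies to large data and uses only the conservation laws. It needs neither integrability nor spectral information.
\end{remark}

\begin{remark}
We do not prove that the non-decaying part converges to solitary waves, nor that the phenomenon is generic. We also treat only perturbations of the zero solution. We expect that the same construction, placed next to a solitary wave, disproves full asymptotic stability for $p<3$, but we do not carry this out.
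\end{remark}

\subsection{Main challenges and outline of the proof}
Write $p=1+2\beta$ with $0<\beta<1$.

\textit{Modulational instability.} A small solution soon has the form $t^{-1/2}e^{ix^2/4t}$ times a slowly varying profile. The nonlinear phase accumulated by time $t$ grows like $t^{1-\beta}$. However small the data, the solution therefore ends up in a semiclassical regime. There its density and velocity obey the Euler system with negative pressure,
\begin{equation}\label{equ:euler}
\rho_t+(\rho v)_x=0,\qquad v_t+vv_x=(\rho^\beta)_x ,
\end{equation}
which is elliptic. A ripple on the uniform expansion $\rho=1/t$, $v=x/t$ can be amplified by more than any power of its wave number. Hence a ripple that no weighted Sobolev norm detects at first can reach order one.

\textit{Formation of droplets.} The hodograph transform turns \eqref{equ:euler} into an axially symmetric Laplace equation. In Section~\ref{sec:hodograph} we use a periodic row of point sources and quadrupoles to build a solution that agrees with the uniform expansion to infinite order at $t=0$. At a later time $T$ it consists of droplets of negative internal energy. In Section~\ref{sec:setup} we cut this flow off with a wide envelope and correct it to an approximate solution of arbitrarily high order.

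\textit{Solvability of the linearized equation.} Errors in the Cauchy problem grow exponentially, so a Gronwall argument cannot produce an exact solution. We instead leave the initial datum free. The problem is of mixed type, since low frequencies are elliptic and high frequencies oscillate. We show in Section~\ref{sec:linear} that it has a right inverse of polynomial size. The key is a monotone quadratic functional, which exists because our flow expands fast enough everywhere: $t\,\partial_xv>\frac23$.

\textit{Control for infinite time.} After time $T$ we cannot follow the solution. We show instead that the droplets keep almost all of their outward momentum. They could only be slowed by tension transmitted through the gaps between them, and a region of density $1/t$ transmits a tension of at most $Ct^{-1-\beta}$. The location of such regions is unknown, and a sup-convolution selects them. The resulting loss of energy per droplet is $O(T^{-\beta})$, while the binding energy is of the larger order $T^{-2\beta/(2+\beta)}$. Energy conservation then forbids decay. This is done in Section~\ref{sec:criterion}.

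\subsection{Related literature}
For $p\leq3$ there are no non-trivial asymptotically free solutions \cite{Bar84}. Modified scattering at $p=3$ goes back to \cite{Oza91,HN98}; see \cite{KP11,IT15} for other proofs and \cite{Che26} for unweighted data in the defocusing case. For more slowly decaying interactions, the closest earlier results that we know are positive ones in Gevrey classes, for Hartree and related model equations \cite{HKN98,GV01}. We are not aware of an earlier example of a non-decaying solution to \eqref{equ:NLS} with data that are small in a space containing no small solitary waves.

Full asymptotic stability for cubic-order nonlinearities is proved in \cite{CP14,CG23,LL24,Li25}. The results \cite{Mar24,CM24}, which include powers below three, give convergence on compact sets and do not conflict with Theorem~\ref{thm:main}. For the difficulties caused by low powers in related Klein--Gordon problems, see \cite{CDKP26}.

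\textit{Origin of the methods.} The reduction of \eqref{equ:euler} to a Laplace equation is classical. Trubnikov--Zhdanov \cite{TZ87} used it to describe the breakup of a uniform medium into drops, and a single point source gives Talanov's self-similar solution \cite{Tal65}. The semiclassical limit for analytic data is due to G\'erard \cite{Ger93}, and the use of high order approximate solutions in instability problems follows Grenier \cite{Gre00}. Our linear estimate is in the tradition of the multiplier method for equations of mixed type \cite{Fri58}, and our multiplier is modeled on the pseudo-conformal law. Monotonicity of localized momentum was used by Martel--Merle--Tsai \cite{MMT06} for nonlinearities that are flatter than cubic at the origin. To do without flatness we borrow sup-convolutions from viscosity solutions \cite{CIL92} and concave envelopes from sticky particle dynamics \cite{BG98,NS09}.

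\section{Notation}

\noindent{\it Spaces.} For $k\in\Z$ we use the norm $\|f\|_{\Sigma^k}=\|(x^2-\partial_x^2)^{k/2}f\|_{L^2}$, and we write $\Sigma=\Sigma^1$. The inner product on $L^2$ is the real one, $\langle f,g\rangle=\Re\int f\bar g$. We set $\T=\R/\Z$.

\medskip
\noindent{\it Flat functions.} A smooth function on $(0,T]\times\T$ is called \emph{flat} if each of its derivatives is $O(t^j)$ as $t\to0$ for every $j$. If it depends on parameters, we require this for the derivatives in the parameters as well, uniformly.

\medskip
\noindent{\it Constants.} In Sections~\ref{sec:hodograph} and \ref{sec:criterion} implicit constants depend only on $\beta$, except in statements about flatness or decay as $c\to\infty$. In Sections~\ref{sec:setup}--\ref{sec:linear} there is a small parameter $\eps$. Implicit constants there may depend on everything except $\eps$, and $o(1)$ refers to $\eps\to0$. The exponents in $\eps^{-C}$ and $\eps^{-C_k}$ depend only on $\beta$, respectively on $\beta$ and $k$.

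\medskip
\noindent{\it Cauchy theory.} We use the following facts from \cite{Caz03}. For $1<p<5$, solutions to \eqref{equ:NLS} are unique in $C_tH^1$, are bounded in $H^1$, and depend continuously on the data in $H^1$. Data in $\Sigma$ give solutions in $C_t\Sigma$, which satisfy the virial identity.

\section{Hodograph Transform and Periodic Flows}\label{sec:hodograph}

\subsection{Hydrodynamic variables}
For $0<h\leq1$ we consider the rescaled equation
\begin{equation}\label{equ:semi}
ih\psi_t+\tfrac{h^2}2\psi_{xx}+|\psi|^{2\beta}\psi=0 .
\end{equation}
The substitution
\begin{equation}\label{equ:lens}
\psi(t,x)=t^{-1/2}e^{ix^2/(2ht)}V(t,z),\qquad z=x/t,
\end{equation}
turns it into
\begin{equation}\label{equ:V}
\cP(V):=ihV_t+\frac{h^2}{2t^2}V_{zz}+t^{-\beta}|V|^{2\beta}V=0 .
\end{equation}
If $V=e^{\ell+i\phi/h}$ with $\ell,\phi$ real, then $\cP(V)=(ih\cR_1-\cR_2)V$, where
\begin{equation}\label{equ:residuals}
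\cR_1=\ell_t+\frac{\phi_z\ell_z+\frac12\phi_{zz}}{t^2},\qquad
\cR_2=\phi_t+\frac{\phi_z^2}{2t^2}-t^{-\beta}e^{2\beta\ell}-\frac{h^2(\ell_{zz}+\ell_z^2)}{2t^2}.
\end{equation}
To a pair $(\ell,\phi)$ we attach the density, the velocity, and the expansion rate
\[
\rho=t^{-1}e^{2\ell},\qquad v=z+t^{-1}\phi_z,\qquad \theta=v_x=t^{-1}+t^{-2}\phi_{zz},
\]
where $\partial_x=t^{-1}\partial_z$. In the variables $(t,z)$ we also set
\begin{equation}\label{equ:operators}
D=\partial_t+t^{-2}\phi_z\partial_z,\qquad \Delta=\rho^{-1}\partial_x\rho\,\partial_x,\qquad b=2\beta\rho^\beta .
\end{equation}
For $h=0$ the equations $\cR_1=\cR_2=0$ are the potential form of \eqref{equ:euler}. The uniform expansion $(\ell,\phi)=(0,\phi_*)$ with $\phi_*(t)=t^{1-\beta}/(1-\beta)$ solves them for every $h$.

\subsection{A flow that breaks into droplets}

\begin{proposition}\label{prop:cell}
There are constants $\kappa_0\in(0,1)$, $\vartheta>\frac23$, and $T_0\geq25$, depending only on $\beta$, such that the following holds. Let $T\geq T_0$, let $\frac12\leq\eta_*<1$, and put $\kappa=\kappa_0T^{-2\beta/(2+\beta)}$. Then there are real analytic solutions $(\ell^0,\phi^0)(t,z;\eta)$ to $\cR_1=\cR_2=0$ with $h=0$ on $(0,3T)\times\T$, depending smoothly on $\eta\in[0,\eta_*]$, with these properties:
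\begin{enumerate}[leftmargin=1.8em]
\item The functions $\ell^0$ and $\phi^0-\phi_*$ are flat and vanish for $\eta=0$. Moreover, $\int_\T e^{2\ell^0}\ud z=1$.
\item The expansion rate satisfies $t\theta\geq\vartheta$.
\item For $\eta=\eta_*$ and $t=T$ we have $|v|\leq\frac12$ on $|x|\leq\frac T2$, and
\begin{align}
\int_{|x|<T/2}\rho\Big(\frac{v^2}2-\frac{\rho^\beta}{1+\beta}\Big)\ud x&\leq(1-\eta_*)-\frac\kappa4,\label{equ:cell_energy}\\
\rho&\leq\frac{2(1-\eta_*)}T\qquad\text{for }\frac T5\leq|x|\leq\frac T2.\label{equ:void}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} (Hodograph equations)
Let $\gamma=1+2/\beta$. We write the density as $\rho=\varrho(c):=(\sqrt\beta\,c/2)^{2/\beta}$ with $c>0$, and we set $\alpha(c)=\sqrt\beta\,\varrho(c)^{1+\beta/2}$. This is a constant multiple of $c^\gamma$. In the mass coordinate $m$, defined by $\ud m=\rho\ud x-\rho v\ud t$, the system \eqref{equ:euler} reads
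\begin{equation}\label{equ:lagr}
c_t=-\alpha v_m,\qquad v_t=\alpha c_m .
\end{equation}
The inverse of a local diffeomorphism $(c,v)\mapsto(t,m)=(\tau(c,v),\fm(c,v))$ solves \eqref{equ:lagr} if and only if
\begin{equation}\label{equ:hodo}
\fm_v=-\alpha\tau_c,\qquad \fm_c=\alpha\tau_v .
\end{equation}
The compatibility condition is $\operatorname{div}(\alpha\nabla\tau)=0$. The Jacobian equals $-\alpha|\nabla\tau|^2$, and $\varrho/\alpha=2/(\beta c)$. Hence
\begin{equation}\label{equ:ttheta}
t\theta=t\rho v_m=-\frac2\beta\,\frac{\tau\,\tau_c}{c\,|\nabla\tau|^2}.
\end{equation}

\medskip
\noindent{\bf Step 2.} (Choice of $\tau$)
Let $r=(c^2+v^2)^{1/2}$ and $\Gamma(c,v)=C_\beta r^{-\gamma}$, with $C_\beta$ chosen so that $\int\Gamma\ud v=1/\varrho(c)$. Then $\operatorname{div}(\alpha\nabla\Gamma)=0$ for $c>0$. The kernel $-\alpha\Gamma_c$ has integral one in $v$ and is an approximate identity as $c\to0$. Define the periodic distributions
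\[
\mu^+=(1-\eta)\ud v+\eta\sum_{j\in\Z}\delta_j,\qquad \mu=\mu^+-\eta^2\kappa\sum_{j\in\Z}\delta_j'',
\]
and let $\tau^+=\Gamma*\mu^+$ and $\tau=\Gamma*\mu$, with convolution in $v$. For fixed $v$, the function $\tau^+$ decreases strictly from $+\infty$ to $0$ as $c$ increases. Let $\Omega=\{\tau^+\leq4T\}$. Since $\tau^+\geq(1-\eta_*)/\varrho(c)$, the variable $c$ is bounded below on $\Omega$, uniformly in $\eta$.

Let $r_j$ be the distance from $(c,v)$ to $(0,j)$. On $\Omega$ we have $\eta r_j^{-\gamma}\lesssim T$. As $\kappa=\kappa_0T^{-2/\gamma}$ and $\gamma>2$, this gives $\eta\kappa r_j^{-2}\lesssim\kappa_0$. We also have
\[
|\Gamma_{vv}|\lesssim r^{-2}\Gamma,\qquad |\Gamma_{cvv}|\lesssim r^{-2}|\Gamma_c|,\qquad |\nabla\Gamma_{vv}|\lesssim r^{-3}\Gamma,\qquad |\nabla\Gamma|=\gamma r^{-1}\Gamma .
\]
It follows that on $\Omega$
\[
\tau=(1+O(\kappa_0))\tau^+,\qquad \tau_c=(1+O(\kappa_0))\tau^+_c,\qquad |\nabla\tau|\leq(1+O(\kappa_0))\,\gamma\,(r^{-1}\Gamma)*\mu^+ .
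\]
By the Cauchy--Schwarz inequality and $\Gamma_c=-\gamma cr^{-2}\Gamma$,
\[
\big((r^{-1}\Gamma)*\mu^+\big)^2\leq\tau^+\cdot(r^{-2}\Gamma)*\mu^+=\frac{\tau^+|\tau^+_c|}{\gamma c}.
\]
So the right-hand side of \eqref{equ:ttheta} is at least $(1-O(\kappa_0))\frac2{2+\beta}$ on $\Omega$. Since $\beta<1$, we can fix $\kappa_0$ so that it is at least some $\vartheta>\frac23$. We also arrange that $\tau_c<0$ and $\tau\geq\frac34\tau^+$ on $\Omega$.

\medskip
\noindent{\bf Step 3.} (Inversion)
The function $\tau$ is even and periodic in $v$. Put $\fm=-\int_0^v\alpha\tau_c\ud v'$. Then \eqref{equ:hodo} holds, and $\fm-v$ is odd and periodic. For $0<t<3T$ the set $\{\tau=t\}\cap\Omega$ is a periodic graph $c=c_t(v)$, along which $\ud\fm/\!\ud v=-\alpha|\nabla\tau|^2/\tau_c>0$. Hence $(\tau,\fm)$ is an analytic diffeomorphism from $\Omega\cap\{\tau<3T\}$ onto $(0,3T)\times\R$, and it depends smoothly on $\eta$.

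Define $x(t,m)=\int_0^m\rho^{-1}\ud m'$. Since $(1/\rho)_t=v_m$ and $v(t,0)=0$, we have $x_t=v$. We thus obtain a solution to \eqref{equ:euler}, and it satisfies (2).

The Fourier transform of $\Gamma$ in $v$ has the form $F(c\xi)/\varrho(c)$, where $F$ and its derivatives decay exponentially at infinity. Therefore $\varrho\tau-1$ and $\fm-v$ decay exponentially as $c\to\infty$, with all derivatives. It follows that $t\rho-1$, $v-m$, and $x/t-m$ are flat. The quantity $x(t,m+1)-x(t,m)$ has time derivative one and vanishes as $t\to0$, so it equals $t$. Thus the flow has period one in $z$ and carries unit mass per period. By symmetry, $m=\pm\frac12$ corresponds to $x=\pm\frac t2$ and $v=\pm\frac12$.

Set $\ell^0=\frac12\log(t\rho)$. By \eqref{equ:euler}, the equations $\phi^0_z=t(v-z)$ and $\cR_2=0$ are compatible. They determine $\phi^0$ up to a constant, and $\phi^0$ is periodic because $v-z$ is odd. We fix the constant so that $\phi^0-\phi_*$ is flat. This proves (1).

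\medskip
\noindent{\bf Step 4.} (The state at time $T$)
The energy per unit mass is
\[
\mathcal H=\frac{v^2}2-\frac{\varrho^\beta}{1+\beta}=\frac{v^2}2-\frac{\beta c^2}{4(1+\beta)},
\]
and $\operatorname{div}(\alpha\nabla\mathcal H)=0$. So the field $\alpha((\tau-T)\nabla\mathcal H-\mathcal H\nabla\tau)$ is divergence free. We compute its outward flux from the region $|v|<\frac12$, $c_1<c<c_T(v)$, where $c_1>0$ is small.

On the top, $\ud\fm=\alpha|\nabla\tau|\ud s$, so the flux is the left-hand side of \eqref{equ:cell_energy}. On the sides, $\tau_v=0$, and the flux is $\int_{c_1}^{c_T(1/2)}\alpha(\tau-T)\ud c$. This is non-negative. Indeed, $r_j\geq\frac12$ there, so $\tau_c<0$ for all $c>0$ if $\kappa_0$ is small. On the bottom, the flux is
\[
\int_{-1/2}^{1/2}\mathcal H\,\alpha\tau_c\ud v-\alpha\mathcal H_c\Big(\frac1\varrho-T\Big).
\]
The last term is $O(c_1^2)$. As $c_1\to0$, the function $-\alpha\tau_c$ tends to $\mu$ as a distribution, and uniformly near $v=\pm\frac12$. So the flux through the bottom tends to $-(1-\eta)/24+\eta^2\kappa$. The total flux vanishes, and \eqref{equ:cell_energy} follows.

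Finally, let $\frac T5\leq|x|\leq\frac T2$. By (2) and $v(T,0)=0$ we have $\frac18\leq|v|\leq\frac12$. The point sources and quadrupoles then contribute at most a constant $C=C(\beta)$ to $\tau$. Thus $T\leq C+(1-\eta_*)/\rho$, which gives \eqref{equ:void} if $T_0\geq2C$.
\end{proof}

The next lemma inverts the linearization of $(\cR_1,\cR_2)$ at $h=0$.

\begin{lemma}\label{lem:cell_linear}
Let $D,\Delta,b$ be associated with $(\ell^0,\phi^0)(\cdot;\eta)$. For flat $f_1,f_2$ on $(0,T]\times\T$, the system
\begin{equation}\label{equ:cell_linear}
Dw_1+\tfrac12\Delta w_2=f_1,\qquad Dw_2-bw_1=f_2
\end{equation}
has a flat solution. It is given by a continuous linear operator that depends smoothly on $\eta$.
\end{lemma}

\begin{proof}
Eliminating $w_1=(Dw_2-f_2)/b$ and passing to the variables $(t,m)$, we must solve
\[
\partial_t\big((\beta\rho^\beta)^{-1}\partial_tw_2\big)+\partial_m(\rho^2\partial_mw_2)=f
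\]
for a flat $f$. We extend $f$ by a fixed linear extension operator to a smooth function that vanishes for $t\geq2T$. By \eqref{equ:lagr},
\[
\big((\beta\rho^\beta)^{-1}w_t^2+\rho^2w_m^2\big)\ud t\ud m=\beta^{-1/2}\varrho^{1-\beta/2}(w_c^2+w_v^2)\ud c\ud v .
\]
So the equation becomes $\operatorname{div}(c^{\gamma-2}\nabla w_2)=\tilde f$ in the hodograph variables, and this operator does not depend on $\eta$. The change of variables has derivatives of polynomial size, so flatness is equivalent to rapid decay as $c\to\infty$ with all derivatives.

Extend $\tilde f$ by zero to a half cylinder $(c_0,\infty)\times\T$ that contains $\Omega$ for all $\eta$, with $c_0>0$. For the mean in $v$ we integrate twice from $c=\infty$. For the part with mean zero we solve the Dirichlet problem by the Lax--Milgram lemma, using $2\pi\|w\|_{L^2(\T)}\leq\|w_v\|_{L^2(\T)}$. The same inequality closes the energy estimate with the weight $(j+c)^{j}$ for any $j\geq1$, because the logarithmic derivative of this weight is at most one. Interior elliptic regularity gives rapid decay of all derivatives.
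\end{proof}

\section{Setting up the Analysis}\label{sec:setup}

\subsection{Parameters}
Fix $T$ and $\eta_*$ as in Proposition~\ref{prop:cell}, and let $0<\nu\leq\frac14$. For small $\eps>0$ we set
\begin{equation}\label{equ:parameters}
h=\eps^{1-\beta},\qquad R=\eps^{-\nu},\qquad t_0=h\eps^2R^2,\qquad \Lambda=t_0^{1-\beta}/h .
\end{equation}
Then $\eps^3\leq t_0\leq\eps$, and
\begin{equation}\label{equ:Lambda}
\Lambda=\eps^{(1-\beta)(2-\beta-2\nu)}\leq\eps^{(1-\beta)/2}.
\end{equation}
If $\psi$ solves \eqref{equ:semi} for $t\geq t_0$, then
\begin{equation}\label{equ:rescale}
u(t,x)=(t_0/h)^{1/(2\beta)}\,\psi\big(t_0(1+t),(ht_0/2)^{1/2}x\big)
\end{equation}
solves \eqref{equ:NLS} for $t\geq0$. In terms of \eqref{equ:lens}, its initial datum is
\begin{equation}\label{equ:datum}
u_0(x)=\Lambda^{1/(2\beta)}e^{ix^2/4}\,V\Big(t_0,\frac x{\sqrt2\,\eps R}\Big).
\end{equation}
The factor $\Lambda^{1/(2\beta)}$ is the source of smallness. This is where $p<3$ is essential.

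We use the slow variable $y=\eps z$. Let $\ell_{\rm in}(y)=-\chi_1(|y|-R)$, where $\chi_1$ is smooth and non-decreasing, $\chi_1(s)=0$ for $s\leq1$, and $\chi_1(s)=s-2$ for $s\geq3$. Let $\eta(y)=\eta_*\chi_2(|y|-R)$, where $0\leq\chi_2\leq1$ is smooth, $\chi_2(s)=1$ for $s\leq-1$, and $\chi_2(s)=0$ for $s\geq0$.

\subsection{The approximate solution}

\begin{proposition}\label{prop:approx}
For every $n\geq1$ and all small $\eps$ there are smooth real functions $\ell,\phi$ on $[t_0,T]\times\R$ with the following properties, uniformly in $(t,z)$:
\begin{enumerate}[leftmargin=1.8em]
\item The residuals $\cR_1,\cR_2$ and their $z$-derivatives are $O(\eps^n)$.
\item For $|y|\leq R+1$, the difference $(\ell,\phi)-(\ell^0,\phi^0)(t,z;\eta(\eps z))$ and its $z$-derivatives are $O(ht^j)$ for every $j$.
\item For $|y|\geq R$ we have $\ell=\ell_{\rm in}(y)+O(R^{-2})$, and for $j\geq1$
\[
\partial_z^j\ell=O(\eps^j),\qquad \partial_z^j\phi=O\big(\eps^j(t^{1-\beta}+h)\big).
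\]
\item At $t=t_0$, the functions $\ell-\ell_{\rm in}(y)$ and $\phi-\phi_*$ and their $z$-derivatives are $O(\eps^j)$ for every $j$.
\end{enumerate}
In particular, if $\theta^0(t,z)$ denotes the expansion rate of the periodic flow with parameter $\eta(\eps z)$, then
\begin{equation}\label{equ:theta_close}
t\theta=t\theta^0+o(1).
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} (The envelope)
Starting from $(\ell^{(0)},\phi^{(0)})=(\ell_{\rm in},\phi_*)$, define functions of $(t,y)$ by
\begin{align*}
\ell^{(j+1)}&=\ell_{\rm in}-\eps^2\int_{t_0}^ts^{-2}\big(\phi^{(j)}_y\ell^{(j)}_y+\tfrac12\phi^{(j)}_{yy}\big)\ud s,\\
\phi^{(j+1)}&=\phi_*(t_0)+\int_{t_0}^t\Big(s^{-\beta}e^{2\beta\ell^{(j+1)}}-\frac{\eps^2(\phi^{(j)}_y)^2}{2s^2}+\frac{h^2\eps^2\big(\ell^{(j+1)}_{yy}+(\ell^{(j+1)}_y)^2\big)}{2s^2}\Big)\ud s .
\end{align*}
Let $\varpi(t)=t^{1-\beta}+h$. By \eqref{equ:parameters},
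\[
\eps^2\int_{t_0}^Ts^{-2}\varpi(s)\ud s\lesssim(\Lambda+1)R^{-2},\qquad h^2\eps^2\int_{t_0}^Ts^{-2}\ud s\leq hR^{-2}.
\]
The derivatives of $\ell_{\rm in}$ are bounded uniformly in $R$, and $\ell_{\rm in}\leq0$. An induction on $j$ therefore gives, in every norm $C^i_y$,
\begin{gather*}
\ell^{(j)}-\ell_{\rm in}=O(R^{-2}),\qquad\phi^{(j)}=O(\varpi),\\
\ell^{(j+1)}-\ell^{(j)}=O(R^{-2j}),\qquad \phi^{(j+1)}-\phi^{(j)}=O(R^{-2j}\varpi).
\end{gather*}
So $(\ell^{(j+1)},\phi^{(j+1)})$ has residuals $O(t_0^{-2}R^{-2j})$, which is $O(\eps^n)$ for large $j$. The iteration is local in $y$. Hence every iterate equals $(0,\phi_*)$ for $|y|\leq R+1$.

\medskip
\noindent{\bf Step 2.} (The droplets)
Let $\mathcal F$ be the class of functions of $(t,y,z)\in(0,T]\times\R\times\T$ that are supported in $|y|\leq R$ and are flat, uniformly in $y$ and $\eps$. We look for $(\ell,\phi-\phi_*)\in\mathcal F^2$, and we replace $\partial_z$ by $\partial_z+\eps\partial_y$ in \eqref{equ:residuals}. Since $\eps\leq h$, the pair $(\ell^0,\phi^0)(t,z;\eta(y))$ has residuals in $h\mathcal F$.

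Suppose that we have found a pair that differs from it by an element of $h\mathcal F^2$ and has residuals $h^j(f_1,f_2)$, with $f_1,f_2\in\mathcal F$ and $j\geq1$. We solve \eqref{equ:cell_linear} for each $y$ by Lemma~\ref{lem:cell_linear} and subtract $h^j(w_1,w_2)$. The new residuals lie in $h^{j+1}\mathcal F$. After finitely many steps they are $O(\eps^n)$.

We evaluate the result at $y=\eps z$ and use it for $|y|\leq R+1$. For $|y|\geq R$ we use the envelope from Step~1. Both equal $(0,\phi_*)$ on the overlap. This gives (1)--(3), and (4) follows from flatness and $t_0\leq\eps$. For \eqref{equ:theta_close} we note that $\eps^2\varpi(t)/t\lesssim R^{-2}$.
\end{proof}

We write $V_a=e^{\ell+i\phi/h}$, and we denote by $\cL$ the real-linear differential of $\cP$ at $V_a$:
\begin{equation}\label{equ:L}
\begin{gathered}
\cL=\cL_0+\cV,\qquad \cL_0=ih\partial_t+\frac{h^2}{2t^2}\partial_z^2,\\
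\cV W=t^{-\beta}e^{2\beta\ell}\big((1+\beta)W+\beta e^{2i\phi/h}\overline W\big).
\end{gathered}
\end{equation}
The operator $\cV$ is symmetric. By Proposition~\ref{prop:approx}, its coefficients and their first two $z$-derivatives are bounded by $\eps^{-C}\jz^{-4}$. Moreover,
\begin{equation}\label{equ:Va_bounds}
|V_a|\lesssim1,\qquad |\partial_zV_a|\leq\eps^{-C}|V_a|,\qquad \|\cP(V_a)\|_{L^2\Sigma}\leq\eps^{n-C}.
\end{equation}
Here and below, space-time norms of functions of $(t,z)$ are taken over $[t_0,T]$.

\section{Main Propositions and Proof of Theorem~\ref{thm:main}}

\subsection{The two main propositions}
The first proposition solves the linearized equation with a polynomial loss. The initial value is part of the output.

\begin{proposition}[Right inverse]\label{prop:inverse}
Let $k\geq1$. If $n\geq n_0(\beta)$ and $\eps$ is small, then there is a real-linear map $\cS\colon L^2L^2\to C_tL^2$ such that $\cL\cS f=f$ and
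\[
\|\cS f\|_{L^\infty L^2}+\|(\cS f)(t_0)\|_{\Sigma^k}\leq\eps^{-C_k}\|f\|_{L^2L^2},\qquad \|\cS f\|_{L^\infty\Sigma}\leq\eps^{-C_k}\|f\|_{L^2\Sigma}.
\]
\end{proposition}

The second proposition is independent of the preceding construction. Given $T>0$ and an integer $L\geq1$, let $A(x)$ be the set of integers $\omega\in[-L,L]$ within distance $\frac45$ of the point of $[-L,L]$ closest to $x/T$. For $f\in H^1(\R)$ define
\[
\cB(f)=\int_\R\Big(\frac12\max_{\omega\in A(x)}|hf_x-i\omega f|^2-\frac{|f|^{2+2\beta}}{1+\beta}\Big)\ud x .
\]
In essence this is the sum over the cells $|x-\omega T|<T/2$ of the energy in the frame moving with velocity $\omega$.

\begin{proposition}[Absence of decay]\label{prop:criterion}
There is a constant $C_*=C_*(\beta)$ such that the following holds. Let $0<h\leq1$, $T\geq25$, and $L\geq1$. Let $\psi$ solve \eqref{equ:semi} with $\psi(T)\in\Sigma$. Suppose that $|\psi(T)|^2$ has mass at most $2$ on every interval of length $T$ and on the set $\{|x|\geq(L-1)T\}$. If
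\begin{equation}\label{equ:criterion}
\cB(\psi(T))+C_*LT^{-\beta}<0,
\end{equation}
then $\liminf_{t\to\infty}\|\psi(t)\|_{L^{2+2\beta}}>0$.
\end{proposition}

These propositions are proved in Sections~\ref{sec:linear} and \ref{sec:criterion}.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
\noindent{\bf Step 1.} (Choice of constants)
Since $2\beta/(2+\beta)<\beta$, we can fix $T\geq T_0$ so large that $C_*T^{-\beta}\leq\kappa/16$. We set $\eta_*=1-\kappa/32$. Given $k$, we fix $\nu\leq\frac14$ with $(2k+1)\nu<(1-\beta)/(4\beta)$. We then take $n$ large depending on $k$, and finally $\eps$ small.

\medskip
\noindent{\bf Step 2.} (An exact solution)
Write $\cP(V_a+W)=\cP(V_a)+\cL W+\cQ(W)$, and let $\sigma=\min\{1,2\beta\}$. For $|W|,|W'|\leq1$ we claim that
\begin{align*}
|\cQ(W)-\cQ(W')|&\leq\eps^{-C}(|W|+|W'|)^\sigma|W-W'|,\\
|\partial_z\cQ(W)|&\leq\eps^{-C}|W|^\sigma(|W|+|W_z|).
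\end{align*}
The first bound holds because $N(V)=|V|^{2\beta}V$ is of class $C^{1,\sigma}$ on bounded sets. For the second we write
\[
t^\beta\partial_z\cQ(W)=\big(N'(V_a+W)-N'(V_a)\big)W_z+\big(N'(V_a+W)-N'(V_a)-N''(V_a)W\big)\partial_zV_a .
\]
The last bracket, multiplied by $|V_a|$, is $O(|V_a|^{2\beta-1}|W|^2)$ if $|W|\leq\frac12|V_a|$, and it is $O(|W|^{1+2\beta})$ otherwise. The claim now follows from \eqref{equ:Va_bounds}.

The ball $\|W\|_{L^\infty\Sigma}\leq\eps^{n/2}$ is complete for the metric of $L^\infty L^2$. On it,
\[
\|\cP(V_a)+\cQ(W)\|_{L^2\Sigma}\leq\eps^{-C}\big(\eps^n+\eps^{(1+\sigma)n/2}\big),
\]
and $\cQ\colon L^\infty L^2\to L^2L^2$ has Lipschitz constant at most $\eps^{\sigma n/2-C}$. By Proposition~\ref{prop:inverse}, the map $W\mapsto-\cS(\cP(V_a)+\cQ(W))$ is a contraction of this ball if $n$ is large. Its fixed point gives a solution $V=V_a+W\in C_t\Sigma$ to \eqref{equ:V} with
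\begin{equation}\label{equ:W_small}
\|W\|_{L^\infty\Sigma}+\|W(t_0)\|_{\Sigma^k}\leq2\eps^{n/2}.
\end{equation}
Let $\psi$ and $\psi_a$ correspond to $V$ and $V_a$ under \eqref{equ:lens}. We continue $\psi$ to all $t\geq t_0$ and define $u$ by \eqref{equ:rescale}.

\medskip
\noindent{\bf Step 3.} (Smallness of the datum)
The function $e^{\ell_{\rm in}(x/(\sqrt2R))}$ has bounded derivatives and decays exponentially beyond $|x|\sim R^2$. By \eqref{equ:datum}, \eqref{equ:Lambda}, \eqref{equ:W_small}, and Proposition~\ref{prop:approx}(4),
\[
\|u_0\|_{\Sigma^k}\lesssim\eps^{\frac{1-\beta}{4\beta}}R^{2k+1}+\eps^{n/2-C_k}=o(1).
\]

\medskip
\noindent{\bf Step 4.} (Verification of the criterion)
Let $L=\lceil2R/\eps\rceil$. By \eqref{equ:W_small} we have $\|\psi(T)-\psi_a(T)\|_{H^1}\leq\eps^{n/2-C}$. For large $n$, replacing $\psi$ by $\psi_a$ therefore changes $\cB$ and the local masses by $o(1)$.

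By Propositions~\ref{prop:cell}(1) and \ref{prop:approx}, the mass of $\psi_a(T)$ is at most $1+o(1)$ on every interval of length $T$. It is $o(1)$ on $\{|x|\geq(L-1)T\}$. Next,
\[
|h\partial_x\psi_a-i\omega\psi_a|^2=\rho\big((v-\omega)^2+O(h^2)\big)\qquad\text{at }t=T.
\]
The region $|y|\leq R-1$ contains $L(1+o(1))$ full cells $|x-\omega T|\leq T/2$. On each of them, $(\rho,v-\omega)$ is within $O(h)$ of a translate of the flow from Proposition~\ref{prop:cell}(3). We have $A(x)=\{\omega\}$ for $|x-\omega T|<T/5$. On the rest of the cell, $A(x)$ also contains the nearer neighbor $\omega'$, and $|v-\omega'|\leq1+O(h)$. By \eqref{equ:cell_energy} and \eqref{equ:void}, each such cell contributes at most $2(1-\eta_*)-\kappa/4+o(1)$ to $\cB$.

The remainder of $|z|\leq L$ has mass $O(1/\eps)$ and contributes $O(1/\eps)=o(L)$. The region $|z|>L$ contributes $O(\eps^{-3}e^{-2R})$. Altogether,
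\[
\frac{\cB(\psi(T))}L+C_*T^{-\beta}\leq\frac\kappa{16}-\frac\kappa4+\frac\kappa{16}+o(1)<0 .
\]

\medskip
\noindent{\bf Step 5.} (Conclusion)
Fix $\eps$ so small that the last inequality holds and $\|u_0\|_{\Sigma^k}<\eps_0$. The hypotheses of Proposition~\ref{prop:criterion} hold with strict inequalities, so they are stable under small perturbations of $\psi(T)$ in $H^1$. By continuous dependence, they hold for all data in a neighborhood $\mathcal O$ of $u_0$ in $\Sigma^k$, which we take inside the ball of radius $\eps_0$. For these data, $\|u(t)\|_{L^{p+1}}$ is positive, continuous, and has a positive lower limit. Thus its infimum is positive. Since $u$ is bounded in $L^2\cap L^\infty$, interpolation gives the same conclusion for all $2<q\leq\infty$.

The last assertion follows from the density of $C_c^\infty$ in $\Sigma^k$, applied with $k=j$ and $\eps_0=1/j$.
\end{proof}

\section{Solvability of the Linearized Equation}\label{sec:linear}

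We prove Proposition~\ref{prop:inverse} by duality. The operator $\cL$ is formally symmetric, so we need an a priori estimate for $\cL$ itself.

\subsection{The multiplier estimate}

\begin{lemma}\label{lem:multiplier}
Let $n\geq n_0(\beta)$ and let $\eps$ be small. If $W\in C_tH^1$, $\cL W\in L^2H^1$, and $W(T)=0$, then
\[
\|W\|_{L^2H^1}\leq\eps^{-C}\big(\|\cL W\|_{L^2H^1}+\|W(t_0)\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
By approximating $\cL W$, we may assume that $W$ is smooth in $z$.

\medskip
\noindent{\bf Step 1.} (Hydrodynamic form)
Write $W=V_a(w_1+iw_2/h)$ with $w_1,w_2$ real. Define real functions $F_1,F_2$ by
\begin{equation}\label{equ:F}
V_a(ihF_1-F_2)=\cL W-(ih\cR_1-\cR_2)W .
\end{equation}
In the notation \eqref{equ:operators}, a direct computation gives
\begin{equation}\label{equ:w_system}
Dw_1+\tfrac12\Delta w_2=F_1,\qquad Dw_2-\tfrac{h^2}2\Delta w_1-bw_1=F_2 .
\end{equation}
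Let $\ud\mathsf m=e^{2\ell}\ud z$. The operator $\Delta$ is symmetric for this measure, and
\begin{equation}\label{equ:rules}
\begin{gathered}
\frac{\mathrm d}{\mathrm dt}\int f\ud\mathsf m=\int(Df+2\cR_1f)\ud\mathsf m,\\
D\partial_x=\partial_xD-\theta\partial_x,\qquad Db=(-\beta\theta+2\beta\cR_1)b .
\end{gathered}
\end{equation}
We set
\[
a_1=\tfrac{h^2}4(\partial_xw_1)^2,\qquad a_2=\tfrac14(\partial_xw_2)^2,\qquad a_3=\tfrac12bw_1^2,\qquad \cD=\int_{t_0}^T\!\!\int(a_1+a_2+a_3)\ud\mathsf m\ud t .
\]

\medskip
\noindent{\bf Step 2.} (A monotone functional)
Let $\mathcal E=\int(a_1+a_2-a_3)\ud\mathsf m$, and let $g(t,z)$ be a smooth function. By \eqref{equ:w_system} and \eqref{equ:rules},
\begin{align*}
\mathcal E'&=\int\theta\,(-2a_1-2a_2+\beta a_3)\ud\mathsf m+\cdots,\\
\frac{\mathrm d}{\mathrm dt}\int gw_1w_2\ud\mathsf m&=\int\Big(2g(a_2-a_1+a_3)+(Dg)w_1w_2+\frac{g_x}2\big(w_2\partial_xw_2-h^2w_1\partial_xw_1\big)\Big)\ud\mathsf m+\cdots .
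\end{align*}
The dots stand for two kinds of terms. Those of the first kind are products of $\cR_1$ with $a_1,a_2,a_3$, or $gw_1w_2$. Those of the second kind are bilinear in $(w_j,\partial_xw_j)$ and $(F_j,\partial_xF_j)$. Consider
\[
\mathcal J=t\mathcal E+\frac12\int gw_1w_2\ud\mathsf m .
\]
The main part of $\mathcal J'$ is the integral of
\begin{equation}\label{equ:main_part}
(1-2t\theta-g)a_1+(1-2t\theta+g)a_2+(\beta t\theta-1+g)a_3 .
\end{equation}
For $g=1-t\theta$ the three coefficients would be $-t\theta$, $2-3t\theta$, and $-(1-\beta)t\theta$. These are strictly negative when $t\theta\geq\vartheta>\frac23$.

We take $g=\chi(t)(1-t\theta^0)$, where $\chi$ is a cutoff with $\chi=0$ for $t\leq t_1$ and $\chi=1$ for $t\geq2t_1$. Since $1-t\theta^0$ is flat, we can fix $t_1>0$, independent of $\eps$, so that $|1-t\theta^0|$ is as small as we like for $t\leq2t_1$. By \eqref{equ:theta_close} and Proposition~\ref{prop:cell}(2), the expression \eqref{equ:main_part} is then at most $-c(a_1+a_2+a_3)$ for some $c>0$.

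The function $g$ is supported in $Q=[t_1,T]\times\{|z|\leq R/\eps\}$. On a unit neighborhood of this set in $z$, the quantities $g$, $Dg$, and $g_x$ are bounded, and $\rho\sim b\sim1$. We integrate $\mathcal J'$ in time and use $\mathcal J(T)=0$. Writing $\|F\|=\|V_aF_1\|_{L^2H^1}+\|V_aF_2\|_{L^2H^1}$ and using \eqref{equ:Va_bounds}, we obtain
\[
\cD\lesssim(h+\eps^n)\cD+\|w_2\|_{L^2(Q)}\cD^{1/2}+\eps^{-C}\big(\|W(t_0)\|_{H^1}^2+\|F\|\,\|W\|_{L^2H^1}\big).
\]
For small $\eps$ this gives
\begin{equation}\label{equ:D_bound}
\cD\lesssim\|w_2\|_{L^2(Q)}^2+\eps^{-C}\big(\|W(t_0)\|_{H^1}^2+\|F\|\,\|W\|_{L^2H^1}\big).
\end{equation}

\medskip
\noindent{\bf Step 3.} (Removal of the lower order term)
Cover $Q$ by the boxes $Q_j=(t_1,T)\times(j,j+1)$ that meet it, $j\in\Z$, and let $\cD_j$ be the part of $\cD$ that comes from $Q_j$. We claim that for every $d>0$ there is a constant $C_d$ such that, for small $\eps$,
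\begin{equation}\label{equ:compact}
\|w_2\|^2_{L^2(Q_j)}\leq d\,\cD_j+C_d\|(F_1,F_2)\|^2_{L^2(Q_j)} .
\end{equation}
Otherwise there is a sequence with $\eps\to0$ along which $\|w_2\|_{L^2(Q_j)}=1$, $\cD_j\leq1/d$, and $(F_1,F_2)\to0$ in $L^2(Q_j)$. We translate the boxes to $j=0$ and extend $w_1,w_2$ by zero to $T<t<2T$. By Proposition~\ref{prop:approx}(2), along a subsequence the coefficients of \eqref{equ:w_system} converge to those of a periodic flow with some parameter $\eta$.

The functions $w_1$, $h\partial_zw_1$, and $\partial_zw_2$ are bounded in $L^2$. By \eqref{equ:w_system}, $\partial_tw_2$ is bounded in $L^2H^{-1}$. By the Aubin--Lions lemma, along a subsequence $w_2$ converges strongly in $L^2$, and $w_1$ converges weakly. Since $W(T)=0$, the limits solve \eqref{equ:cell_linear} with $f_1=f_2=0$ on $(t_1,2T)\times(0,1)$. Thus
\[
D(b^{-1}Dw_2)+\tfrac12\Delta w_2=0 .
\]
This equation is elliptic with analytic coefficients, so the limit $w_2$ is analytic. It vanishes for $t>T$, hence everywhere. This contradicts $\|w_2\|_{L^2}=1$ and proves \eqref{equ:compact}.

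Summing \eqref{equ:compact} over $j$ with $d$ small, we deduce from \eqref{equ:D_bound} that
\begin{equation}\label{equ:D_final}
\cD\leq\eps^{-C}\big(\|W(t_0)\|_{H^1}^2+\|F\|^2+\|F\|\,\|W\|_{L^2H^1}\big).
\end{equation}

\medskip
\noindent{\bf Step 4.} (Conclusion)
We have $\cV W=t^{-\beta}e^{2\beta\ell}W+V_abw_1$, and the first term does not affect the $L^2$ norm. Hence
\[
\|W\|_{L^\infty L^2}\leq\eps^{-C}\big(\cD^{1/2}+\|\cL W\|_{L^2L^2}\big).
\]
By \eqref{equ:Va_bounds} we also have $\|W\|_{L^2H^1}\leq\eps^{-C}(\cD^{1/2}+\|W\|_{L^2L^2})$. By \eqref{equ:F},
\[
\|F\|\leq\eps^{-C}\big(\|\cL W\|_{L^2H^1}+\eps^n\|W\|_{L^2H^1}\big).
\]
We combine these bounds with \eqref{equ:D_final}. For $n\geq n_0(\beta)$ the term with $\eps^n$ is absorbed.
\end{proof}

\subsection{Smoothing estimates}
In the time variable $s=-h/(2t)$ we have $\cL_0=\frac{h^2}{2t^2}(i\partial_s+\partial_z^2)$, and $s$ ranges over an interval of length at most $\eps^{-C}$. We recall the local smoothing estimate \cite{KPV91},
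\[
\big\||\partial_z|^{1/2}e^{is\partial_z^2}f\big\|_{L^\infty_zL^2_s}\lesssim\|f\|_{L^2}.
\]
Let $\cL_0Z=F$, where $Z$ vanishes at $t_0$ or at $T$. Duhamel's formula, the smoothing estimate, and its dual give, for $j\in\{0,\frac12,1\}$,
\begin{align}
\|Z\|_{L^\infty H^j}+\|\jz\cV Z\|_{L^2H^{j+1/2}}&\leq\eps^{-C}\|F\|_{L^2H^j},\label{equ:S1}\\
\|Z\|_{L^\infty H^{j+1/2}}&\leq\eps^{-C}\|\jz F\|_{L^2H^j}.\label{equ:S2}
\end{align}
Commuting $z$ with the free flow, we also have
\begin{equation}\label{equ:S3}
\|Z\|_{L^\infty\Sigma}\leq\eps^{-C}\|F\|_{L^2\Sigma}.
\end{equation}

\begin{lemma}\label{lem:dual}
Let $n$ and $\eps$ be as in Lemma~\ref{lem:multiplier}. If $Z\in C_tL^2$, $\cL Z\in L^2L^2$, and $Z(T)=0$, then
\[
\|Z\|_{L^2L^2}\leq\eps^{-C_k}\big(\|\cL Z\|_{L^2L^2}+\|Z(t_0)\|_{\Sigma^{-k}}\big).
\]
\end{lemma}

\begin{proof}
Let $F=\cL Z$. Solve $\cL_0Z_1=F$ and $\cL_0Z_2=-\cV Z_1$ with zero data at $T$, and put $Z'=Z-Z_1-Z_2$. By \eqref{equ:S1},
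\[
\|Z_1\|_{L^\infty L^2}+\|Z_2\|_{L^\infty L^2}+\|\jz\cV Z_2\|_{L^2H^1}\leq\eps^{-C}\|F\|_{L^2L^2}.
\]
Since $\cL Z'=-\cV Z_2$ and $Z'(T)=0$, we have $Z'\in C_tH^1$. Lemma~\ref{lem:multiplier} gives
\[
\|Z'\|_{L^2H^1}\leq\eps^{-C}\big(\|F\|_{L^2L^2}+\|Z'(t_0)\|_{H^1}\big).
\]
Since $\cL_0Z'=-\cV(Z'+Z_2)$, the estimates \eqref{equ:S2} and \eqref{equ:S3} give
\[
\|Z'(t_0)\|_{H^{3/2}}+\|Z'(t_0)\|_\Sigma\leq\eps^{-C}\big(\|F\|_{L^2L^2}+\|Z'\|_{L^2H^1}\big).
\]
We now use the interpolation inequality
\[
\|f\|_{H^1}\leq\|f\|_{H^{3/2}}^{2/3}\|f\|_{L^2}^{1/3}\leq\|f\|_{H^{3/2}}^{2/3}\|f\|_\Sigma^{k/(3k+3)}\|f\|_{\Sigma^{-k}}^{1/(3k+3)}
\]
with $f=Z'(t_0)$. By Young's inequality, $\|Z'\|_{L^2H^1}\leq\eps^{-C_k}(\|F\|_{L^2L^2}+\|Z'(t_0)\|_{\Sigma^{-k}})$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inverse}}

\begin{proof}
Let $f\in L^2L^2$. By Lemma~\ref{lem:dual}, the functional $Z\mapsto\int\langle f,Z\rangle\ud t$ is bounded on the space of pairs $(\cL Z,Z(t_0))\in L^2L^2\times\Sigma^{-k}$, where $Z$ is as in that lemma. The Riesz representation theorem gives $W\in L^2L^2$ and $W_0\in\Sigma^k$, depending linearly on $f$, such that
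\[
\int_{t_0}^T\langle f,Z\rangle\ud t=\int_{t_0}^T\langle W,\cL Z\rangle\ud t-\langle ihW_0,Z(t_0)\rangle
\]
for all such $Z$, and $\|W\|_{L^2L^2}+\|W_0\|_{\Sigma^k}\leq\eps^{-C_k}\|f\|_{L^2L^2}$. The solution to the Cauchy problem for $\cL$ with source $f$ and datum $W_0$ satisfies the same identity. Since $\cL Z$ ranges over all of $L^2L^2$, this solution is $W$. We set $\cS f=W$.

The bound in $L^\infty L^2$ follows from $\cL_0W=f-\cV W$. If $f\in L^2\Sigma$, then we apply \eqref{equ:S2} to the source $\cV W$, first with $j=0$ and then with $j=\frac12$. This bounds $W$ in $L^\infty H^1$, and hence $\cV W$ in $L^2\Sigma$. We conclude by \eqref{equ:S3}.
\end{proof}

\section{Absence of Decay}\label{sec:criterion}

In this section we prove Proposition~\ref{prop:criterion}. Let $\psi\in C_t\Sigma$ solve \eqref{equ:semi}, and set
\[
\rho=|\psi|^2,\qquad J=h\Im(\bar\psi\psi_x),\qquad \Pi=h^2|\psi_x|^2-\frac{h^2}4\rho_{xx}-\frac\beta{1+\beta}\rho^{1+\beta}.
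\]
Then $\rho_t+J_x=0$ and $J_t+\Pi_x=0$ in the sense of distributions. The conserved mass, momentum, and energy are
\[
M=\int\rho,\qquad P=\int J,\qquad E=\frac{h^2}2\int|\psi_x|^2-U(t),\qquad\text{where }U=\frac1{1+\beta}\int\rho^{1+\beta}.
\]

\subsection{Convexity at points of low density}
The function $\Psi(t,x)=\int(x'-x)_+\,\rho(t,x')\ud x'$ satisfies
\[
\Psi_x=-\int_x^\infty\rho,\qquad\Psi_t=\int_x^\infty J,\qquad \Psi_{xx}=\rho,\qquad \Psi_{tx}=-J,\qquad \Psi_{tt}=\Pi .
\]
Fix an even real function $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$. Let $\lambda(t)=ht^{\beta/2}$, and write
\[
\bar f(t,x)=\int\zeta(\sigma)^2f(t,x+\lambda(t)\sigma)\ud\sigma .
\]
The function $\Phi=\bar\Psi$ is of class $C^2$. Let $a=\frac1{50}$. We call $(t,x)$ a \emph{contact point} if
\begin{equation}\label{equ:contact}
\Phi(t,x+d)\leq\Phi(t,x)+d\,\Phi_x(t,x)+\frac{d^2}{2at}\qquad\text{for all }d\in\R .
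\end{equation}

\begin{lemma}\label{lem:contact}
Let $(t,x)$ be a contact point with $t\geq1$. Then
\begin{align}
\Phi_t(t,x)&=\int_x^\infty\bar J+O(t^{-\beta}),\label{equ:first_derivative}\\
(\partial_t+w\partial_x)^2\Phi(t,x)&\geq-Ct^{-1-\beta}\qquad\text{for all }w\in\R .\label{equ:second_derivative}
\end{align}
\end{lemma}

\begin{proof}
Let $M_0=\int_{x-\lambda}^{x+\lambda}\rho$. Adding \eqref{equ:contact} for $d=\pm3\lambda$ gives
\[
\lambda M_0\leq\int(3\lambda-|x'-x|)_+\,\bar\rho(t,x')\ud x'\leq\frac{9\lambda^2}{at}.
\]
So $M_0\lesssim\lambda/t$. Since $\int\sigma\zeta^2=0$, we have $|\int\sigma\zeta^2\,\Psi_x(t,x+\lambda\sigma)\ud\sigma|\leq M_0$. Now \eqref{equ:first_derivative} follows from $\lambda'M_0\lesssim t^{\beta-2}\leq t^{-\beta}$.

The left-hand side of \eqref{equ:second_derivative} equals
\[
\int\zeta^2\Big[|h\psi_x-i(w+\lambda'\sigma)\psi|^2-\frac{h^2}4\rho_{xx}-\frac\beta{1+\beta}\rho^{1+\beta}+\lambda''\sigma\Psi_x\Big](t,x+\lambda\sigma)\ud\sigma .
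\]
Put $f(\sigma)=|\psi(t,x+\lambda\sigma)|$, and let $\|\cdot\|$ be the norm of $L^2(-1,1)$. Then $\|f\|^2=M_0/\lambda\lesssim1/t$. The first term is at least $h^2\lambda^{-2}\|\zeta f'\|^2=t^{-\beta}\|\zeta f'\|^2$. The second is $O(h^2\lambda^{-2}\|f\|^2)=O(t^{-1-\beta})$ after two integrations by parts. The last is $O(|\lambda''|M_0)=O(t^{\beta-3})$, which is $O(t^{-1-\beta})$.

For the third term we use $\|\zeta f\|_{L^\infty}^2\lesssim\|f\|(\|\zeta f'\|+\|f\|)$ and $\beta<1$ to get
\[
\int\zeta^2f^{2+2\beta}\lesssim\|\zeta f\|_{L^\infty}^{2\beta}\|f\|^2\lesssim t^{-1-\beta/2}\|\zeta f'\|^\beta+t^{-1-\beta}.
\]
By Young's inequality, the third term is therefore at least $-t^{-\beta}\|\zeta f'\|^2-Ct^{-1-\beta}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:criterion}}

\begin{proof}
\noindent{\bf Step 1.} (Cutting points)
For each integer $-L\leq j<L$ let $\xi_j=(j+\frac12)T$, and let $x_j$ maximize
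\[
x\mapsto\Phi(T,x)-\Phi_x(T,\xi_j)(x-\xi_j)-\frac{(x-\xi_j)^2}{2aT}.
\]
Then $(T,x_j)$ is a contact point. The density $\bar\rho(T)$ has mass at most $2$ on intervals of length $T$. So $d=|x_j-\xi_j|$ satisfies $d^2/(2aT)\leq2d(1+d/T)$, and hence $d\leq T/10$.

Define the step function $\omega(x)=-L+\#\{j:x_j<x\}$. Since $\lambda(T)\leq T/5$, we have $\omega(x')\in A(x)$ whenever $|x'-x|\leq\lambda(T)$. Expanding the square in the definition of $\cB$ and averaging over such $x'$, we find
\begin{equation}\label{equ:B_lower}
E-\int\Big(\omega\bar J-\frac{\omega^2}2\bar\rho\Big)(T,x)\ud x\leq\cB(\psi(T)).
\end{equation}
By the hypotheses, each level set of $\omega$ has $\bar\rho(T)$-mass at most $4$. We put
\[
m_j=\int_{x_j}^\infty\bar\rho(T),\qquad P_j=\int_{x_j}^\infty\bar J(T).
\]

\medskip
\noindent{\bf Step 2.} (Persistence of momentum)
Fix $j$ and $w\in\R$. Let $x_j(t)=x_j+w(t-T)$, and define for $t\geq T$ the continuous function
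\[
\Xi(t)=\max_{x\in\R}\Big[\Phi(t,x)+m_jx-\frac{(x-x_j(t))^2}{2at}\Big].
\]
If $\hat x$ is a maximizer at time $t$, then $(t,\hat x)$ is a contact point. Consider the straight line $x(s)=x_j(s)+\frac st(\hat x-x_j(t))$. Along it, the last two terms in the bracket are affine in $s$. Hence $\Xi(s)$ is bounded below by $\Phi(s,x(s))$ plus an affine function, with equality at $s=t$. By \eqref{equ:second_derivative}, $\Xi$ is touched from below at every $t$ by a $C^2$ function whose second derivative there is at least $-Ct^{-1-\beta}$. It follows that
\[
\Xi(t)+C\int_T^t(t-s)s^{-1-\beta}\ud s
\]
is convex.

At $t=T$ the point $x_j$ is a maximizer, by \eqref{equ:contact} and $\Phi_x(T,x_j)=-m_j$. Testing with $x=x_j(t)$ shows that the right derivative of $\Xi$ at $T$ is at least $\Phi_t(T,x_j)$. With \eqref{equ:first_derivative} we conclude that
\begin{equation}\label{equ:Xi}
\Xi(t)\geq\Phi(T,x_j)+m_jx_j+(t-T)(P_j-CT^{-\beta}),\qquad t\geq T .
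\end{equation}
The right-hand side does not depend on $w$.

\medskip
\noindent{\bf Step 3.} (Lower bound for the variance)
Fix $t>T$. For $0<m<M$ let $tY(m)$ be the point that has $\bar\rho(t)$-mass $m$ to its right, and let $G(m)=\int_0^mY$. Then
\[
\int_0^MY^2\ud m=t^{-2}\int x^2\bar\rho(t,x)\ud x,\qquad \Phi(t,x)=\max_{0\leq m\leq M}\big(tG(m)-xm\big).
\]
Maximizing first in $x$, we obtain
\[
\frac{\Xi(t)}t=\max_{0\leq m\leq M}\Big[G(m)+\frac a2(m-m_j)^2-\frac{x_j(t)}t(m-m_j)\Big].
\]
As $w$ varies, $x_j(t)$ takes all real values. The infimum of the right-hand side over $w$ is $\tilde G(m_j)$, where $\tilde G+\frac a2m^2$ is the concave envelope of $G+\frac a2m^2$ on $[0,M]$. Thus \eqref{equ:Xi} yields
\[
\tilde G(m_j)\geq P_j-CT^{-\beta}-o(1)\qquad\text{as }t\to\infty .
\]
Also $\tilde G(0)=0$ and $\tilde G(M)=G(M)=P+o(1)$. Let $\tilde Y=\tilde G'$, and let $\tilde\omega(m)=-L+\#\{j:m<m_j\}$ be the function $\omega$ in the mass variable at time $T$. Summing over $j$, we get
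\begin{equation}\label{equ:sum}
\int_0^M\tilde\omega\tilde Y\ud m\geq\int\omega\bar J(T)\ud x-CLT^{-\beta}-o(1),\qquad \int_0^M\tilde\omega^2\ud m=\int\omega^2\bar\rho(T)\ud x .
\end{equation}

We claim that
\begin{equation}\label{equ:block}
\int_0^MY^2\ud m\geq\int_0^M(2\tilde\omega\tilde Y-\tilde\omega^2)\ud m .
\end{equation}
Almost everywhere on $\{\tilde G=G\}$ we have $\tilde Y=Y$, and the inequality holds pointwise. Let $B$ be a component of $\{\tilde G>G\}$, and denote averages over $B$ by a subscript. On $B$ we have $\tilde Y=Y_B-a(m-m_B)$. Since $\tilde\omega$ is non-increasing,
\[
\int_B(2\tilde\omega\tilde Y-\tilde\omega^2)=|B|(2\tilde\omega_BY_B-\tilde\omega_B^2)+\frac1{2|B|}\iint_{B\times B}\big(2a|m-m'|\,\Theta-\Theta^2\big)\ud m\ud m',
\]
where $\Theta=|\tilde\omega(m)-\tilde\omega(m')|$. The first term is at most $|B|Y_B^2\leq\int_BY^2$. The steps of $\tilde\omega$ have length at most $4$, so $|m-m'|\leq4(\Theta+1)\leq8\Theta$ whenever $\Theta\neq0$. As $16a<1$, the double integral is non-positive. This proves \eqref{equ:block}.

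Let $\mathcal I(t)=\frac12\int x^2\rho\ud x$. Replacing $\rho$ by $\bar\rho$ changes this by $O(M\lambda^2)=o(t^2)$. Combining \eqref{equ:B_lower}, \eqref{equ:sum}, and \eqref{equ:block}, we find a constant $C_*=C_*(\beta)$ such that
\begin{equation}\label{equ:variance}
\liminf_{t\to\infty}\frac{\mathcal I(t)}{t^2}\geq E-\cB(\psi(T))-C_*LT^{-\beta}.
\end{equation}
By \eqref{equ:criterion}, the right-hand side is strictly larger than $E$.

\medskip
\noindent{\bf Step 4.} (Conclusion)
The virial identity reads $\mathcal I''=2E+(2-\beta)U$. Hence \eqref{equ:variance} implies $\int_T^tU\ud s\geq ct$ for some $c>0$ and all large $t$. Since $U$ is bounded and non-negative, it follows that $\int_T^tsU(s)\ud s\geq c't^2$ for some $c'>0$ and all large $t$. Finally, by the virial identity again,
\begin{align*}
0\leq\frac12\|(x+iht\partial_x)\psi\|_{L^2}^2&=\mathcal I-t\mathcal I'+t^2(E+U)\\
&=t^2U(t)-(2-\beta)\int_T^tsU(s)\ud s+\mathrm{const}.
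\end{align*}
Therefore $\liminf_{t\to\infty}U(t)\geq(2-\beta)c'>0$.
\end{proof}

\end{document}
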